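\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ul}{\underline}
\newcommand{\Lo}{\otimes^{L}}
\newcommand{\up}[1]{\lceil #1\rceil}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
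\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{porism}[equation]{Porism}
\theoremstyle{remark}
\newtheorem{subrem}{Remark}[equation]

\begin{document}
\title{The parity of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A polynomial automorphism of $\A^n$ over $\F_q$ permutes the rational
points. For $n\ge2$, Maubach \cite{M1} showed that tame automorphisms
yield every permutation if $q$ is odd or $q=2$, and exactly the even
ones if $q=2^m\ge4$. He asked whether an odd automorphism can exist in
the last case; see also \cite{M2}. It would be a wild automorphism
detected by counting. There is none for $n=2$, since plane automorphisms
are tame; to our knowledge the question has been open for every $n\ge3$.
The parallel question for Cremona transformations goes back to Cantat
\cite{Ca}. For the plane it was studied in \cite{ALNZ} and settled in
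\cite{GLU}.

In this paper, we answer both questions in dimension three. Our main
result (Theorem \ref{main}) is that if $q=2^m\ge4$ then
\[
\operatorname{image}\bigl(\Aut(\A^3_{\F_q})\to
\operatorname{Perm}(\F_q^3)\bigr)=\operatorname{Alt}(\F_q^3).
\]
Likewise, a Cremona transformation of $\bP^3$ which is biregular at the
rational points permutes them evenly (Theorem \ref{cremona}). Both
results come from a Parity Theorem valid in all dimensions (Theorem
\ref{parity}); it implies that every automorphism of a smooth projective
variety with $H^{>0}(X,\cO_X)=0$ is even. We do not settle the two
questions for $n\ge4$. There our proof is conditional on resolution of
singularities; see Porism \ref{higher}.

Our use of localization and devissage in Section \ref{sec:tr} is in the
spirit of Haesemeyer and Weibel \cite{HW}, although
none of their theorems is needed. They discard the monoid sets having
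stabilizers, and then use localization and devissage to reduce
$K'$--theory to the classifying spaces of groups. The sign of a
permutation is a class of this kind: it lies in
$K_1(\mathbf{Sets}_{\mathrm f})=\pi_1^s$. We discard the diagonal from
$X\times X$, so that the group $C_2$ acts freely. Localization and
devissage then reduce the trace of Frobenius to the homology of $BC_2$,
with one copy for each pair of points. This part is a higher form of
Fulton's fixed point formula \cite{Fu}. Traces in $\HH_1$ of a group ring
come from parametrized fixed point theory \cite{GN}, and a spectrum-level
count of points appears in \cite{CWZ}. The new ingredient is the
extension of our trace across the diagonal (Theorem \ref{lift}), which
is where $q\ge4$ is needed.

Orientations of finite sets are introduced in Section \ref{sec:or}.
Sections \ref{sec:tr} and \ref{sec:mackey} set up the traces, and
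Section \ref{sec:diag} constructs the sheaves to which we apply them.
In Section \ref{sec:contr} we dispose of the unwanted local terms.
The Parity Theorem is proved in Section \ref{sec:parity} and applied to
threefolds in Section \ref{sec:three}.

\smallskip
\noindent{\it Notation:}
Unless we say otherwise, $k=\F_q$ with $q=2^m\ge4$, and $F$ is the
$q$th power Frobenius. Schemes are separated and of finite type over $k$,
and varieties are geometrically integral. We regard the bounded derived
category $D^b(S)$ of coherent sheaves as a $k$-linear stable
$\infty$-category. We put $C_2=\{1,\iota\}$, $\Lambda=k[C_2]$ and
$\tr=1+\iota$.

A {\it point} of a complex of vector spaces is a point of its underlying
space. Thus a point of $k[1]$ is a $k$-torsor, a null-homotopy of it is
an element of the torsor, and addition is the usual sum of torsors.

\section{Orientations}\label{sec:or}

\begin{defn}
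Let $\Sigma$ be a finite set. The two orderings of a two-element subset
form a $\Z/2$-torsor, which we extend to a $k$-torsor along
$\Z/2\subset k$. An {\it orientation} of $\Sigma$ is an element of the
sum of these $k$-torsors, taken over all two-element subsets.
\end{defn}

\begin{lem}\label{even}
A permutation of $\Sigma$ which fixes an orientation is even.
\end{lem}

\begin{proof}
A permutation acts on the torsor of orientations by a translation.
Testing on the orientation given by a total order, we see that it
translates by its number of inversions.
\end{proof}

\begin{ex}
Over $\F_2$, the automorphism $(x+yz,y,z)$ of $\A^3$ is a transposition,
so the hypothesis $q\ge4$ cannot be dropped. Neither can the hypothesis
on $H^{>0}(X,\cO_X)$. If $E$ is an ordinary elliptic curve over $k$, the
$2$-Sylow subgroup of $E(k)$ is cyclic and nontrivial, and translation
by a generator is odd.
\end{ex}

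\section{Traces of Frobenius}\label{sec:tr}

\begin{defn}\label{HH}
Let $\Phi$ be an exact $k$-linear endofunctor of a small $k$-linear
stable $\infty$-category $\cC$. We write $\HH(\cC;\Phi)$ for the
realization of the cyclic bar construction
\[
[n]\mapsto\bigoplus_{c_0,\dots,c_n}
\Hom(c_0,c_1)\otimes\cdots\otimes\Hom(c_{n-1},c_n)\otimes\Hom(c_n,\Phi c_0).
\]
We use the following standard properties; see \cite{HSS} and \cite{CP}.

(a) The $0$-simplices give maps $\Hom(c,\Phi c)\to\HH(\cC;\Phi)$. Thus
$\phi:c\to\Phi c$ defines a point $[c,\phi]$. Its class in $\pi_0$ is
additive on cofiber sequences.

(b) Given $a:c\to\Phi c'$ and $b:c'\to c$, the $1$-simplices give a path
between $[c,\Phi(b)a]$ and $[c',ab]$, natural in $a$ and $b$. We call it
{\it rotation} along $b$. The $2$-simplices show that rotation along a
composite is the composite of the rotations. If $b$ is an equivalence,
rotation is the path induced by $b$.

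(c) An exact functor $G:\cC\to\cC'$ with a transformation
$G\Phi\to\Phi'G$ induces a map on $\HH$. By rotation, $\Phi$ itself
induces the identity.

(d) $\HH$ is Morita invariant, and commutes with tensor products and
filtered colimits. It satisfies {\it localization}: a $\Phi$-stable thick
subcategory and its quotient give a fiber sequence.
\end{defn}

\begin{lem}[Devissage]\label{devissage}
Let $Y$ be a closed subscheme of $S$. Then pushforward induces an
equivalence $\HH(D^b(Y);F_*)\simeq\HH(D^b_Y(S);F_*)$.
\end{lem}

\begin{proof}
Let $Y_n$ be defined by the $n$th power of the ideal of $Y$. The category
$D^b_Y(S)$ is the colimit of the $D^b(Y_n)$, so it suffices to treat
$i:Y_n\to Y_{qn}$. Frobenius gives a map $j:Y_{qn}\to Y_n$ with $ji=F$
and $ij=F$. By \ref{HH}(c), $i_*$ and $j_*$ are inverse on $\HH$.
\end{proof}

\begin{ex}\label{koszul}
Let $K$ be the Koszul complex on functions $g_1,\dots,g_r$. There is a
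chain map $K\to F_*K$, given on the factor $\cO\xrightarrow{g_i}\cO$ by
$g_i^{q-1}F$ on the source and $F$ on the target. By additivity, its class
is that of the map $\prod(1-g_i^{q-1})F:\cO\to F_*\cO$.
\end{ex}

\begin{thm}\label{fulton}
For every scheme $S$, pushforward from the rational points is an
equivalence
\[
\bigoplus\nolimits_{s\in S(k)}k\ \simeq\ \HH(D^b(S);F_*).
\]
If $S$ is smooth, every coordinate of $[\cO_S,F]$ is $1$.
\end{thm}

\begin{proof}
By localization, Lemma \ref{devissage} and noetherian induction, we may
assume that $S=\Spec(R)$ is smooth. The graph of $F$ is transverse to
the diagonal, so $\HH$ is the ring of functions on $S(k)$, concentrated
in degree $0$, and $[R,F]=1$. Near a rational point $s$, we may resolve
$k(s)$ by a Koszul complex. By Example \ref{koszul}, its class is the
characteristic function of $s$.
\end{proof}

\begin{subrem}\label{fulton-natural}
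The equivalence is compatible with open restriction and proper
pushforward. The functor $-\otimes K$ multiplies the summand of $s$ by
$\prod(1-g_i(s)^{q-1})$, so it is the identity there if all the $g_i$
vanish at $s$. As the complexes involved lie in degree $0$, there is no
choice of homotopies in these assertions.
\end{subrem}

\section{Mackey functors}\label{sec:mackey}

\begin{defn}
A {\it (cohomological) Mackey functor} $M=(A\rightleftarrows B)$ is a pair
of vector spaces with maps $r:A\to B$ and $t:B\to A$ such that $tr=0$.
These are the modules over a $5$-dimensional algebra $\Gamma$, of global
dimension $2$. Let $e\in\Gamma$ be the idempotent with $eM=B$. Then
$e\Gamma e=\Lambda$, with $\iota=1+rt$. The ideal $J=\Gamma e\Gamma$ has
quotient $\Gamma/J=k$, and we put $J_3=J\Lo_\Gamma J\Lo_\Gamma J$.

A $\Lambda$-module $B$ gives a Mackey functor
$\ul B=(B^{C_2}\rightleftarrows B)$, where $r$ is the inclusion and $t$
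is $\tr$.
\end{defn}

The minimal projective resolution of $\Gamma/J$ shows that
\begin{equation}\label{Psi}
\Psi M:=(\Gamma/J)\Lo_\Gamma M=
\bigl[A\xrightarrow{\,r\,}B\xrightarrow{\,t\,}A\bigr],
\end{equation}
in cohomological degrees $-2,-1,0$.

\begin{lem}\label{J}
{\rm(a)} For a $\Lambda$-module $B$, $\Psi\ul B$ is the Tate group
$\hat H^0(B)$ in degree $0$, and
$J\Lo_\Gamma\ul B=(\tr B\rightleftarrows B)$. Hence if $B'\subset B$ and
$(B')^{C_2}\subset\tr B$, the inclusion lifts naturally to
$\ul{B'}\to J\Lo_\Gamma\ul B$.

{\rm(b)} A bounded complex $M$ is acyclic if $eM$ and $\Psi M$ are.
\end{lem}

\begin{proof}
Part (a) is immediate from \eqref{Psi}. If $eM$ is acyclic, the top
cohomology of $\Psi M$ is that of $M$, whence (b).
\end{proof}

Let $T$ denote $\HH(\Perf\Gamma;J_3\Lo_\Gamma-)$. Since
$J\Lo_\Gamma\Gamma e=\Gamma e$, the functor $\Gamma e\Lo_\Lambda-$ induces
a map from the Hochschild homology $\HH(\Lambda)$ to $T$.

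\begin{lem}\label{T}
The map $\HH(\Lambda)\to T$ is an isomorphism on $\pi_i$ for $i\le1$.
\end{lem}

\begin{proof}
Let $C$ be the cone of the bimodule map
$\Gamma e\Lo_\Lambda e\Gamma\to\Gamma$. It is connective, and $eC=0$.
The cone of $\HH(\Lambda)\to T$ is the Hochschild homology of $\Gamma$
with coefficients in $J_3\Lo_\Gamma C$. By \eqref{Psi},
$\Psi(\Gamma/J)=k\oplus k[2]$, so $J\Lo_\Gamma(\Gamma/J)=(\Gamma/J)[1]$.
Thus $J\Lo_\Gamma-$ raises by one the connectivity of any bounded below
complex killed by $e$. Hence the cone has no homotopy below degree $3$.
\end{proof}

Now $\HH(\Lambda)$ is the complex of chains on the free loop space of
$BC_2$. It is the sum of two copies of $C_*(BC_2;k)$, indexed by $1$ and
$\iota$. Map the first copy to $k[1]$ by the generator of $H^1(BC_2;\F_2)$,
and the second by zero. By Lemma \ref{T}, this extends to a map
\[
w:T\to k[1].
\]

\begin{defn}\label{local}
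Let $D^b(S,\Gamma)=D^b(S)\otimes\Perf\Gamma$ be the bounded derived
category of coherent sheaves of Mackey functors, and let
$\Phi=F_*(J_3\Lo_\Gamma-)$. Theorem \ref{fulton} gives
$\HH(D^b(S,\Gamma);\Phi)=\bigoplus_{s\in S(k)}T$. The {\it local term}
$t_s(M)$ of $\phi:M\to\Phi M$ is the $k$-torsor obtained by applying $w$
to the $s$th coordinate of $[M,\phi]$. Remark \ref{fulton-natural} yields
the following properties, all compatible with rotation.
\begin{enumerate}
\item[(T1)] $t_s(M)$ depends only on an open neighborhood of $s$.
\item[(T2)] If $\pi$ is proper then
$t_s(R\pi_*M)=\sum_{\pi(s')=s}t_{s'}(M)$.
\item[(T3)] If $S$ is proper and $R\Gamma(S,M)=0$ then $\sum_st_s(M)$ has a
canonical element, compatible with (T2). (Push forward to a point.)
\item[(T4)] $t_s(M\otimes K)=t_s(M)$ if $K$ is the Koszul complex on
functions vanishing at $s$.
\end{enumerate}
\end{defn}

\begin{ex}\label{free}
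Let $p:U\to V$ be an \'etale double cover of a smooth scheme, and
$L=p_*\cO_U$. Then $\ul L=\Gamma e\Lo_\Lambda L$, so
$J_3\Lo_\Gamma\ul L=\ul L$ and Frobenius is a map $\ul L\to\Phi\ul L$.
The functor $-\otimes\ul L$ on $D^b(V)$ commutes with pushforward from
points. By Theorem \ref{fulton}, $t_s(\ul L)$ is therefore the image
under $w$ of $[L(s),F]\in\HH(\Lambda)$.

If $s$ splits in $U$, then $F=1$ on $L(s)$, and $t_s(\ul L)$ is the
$k$-torsor induced by the two points of $p^{-1}(s)$. If $s$ is inert,
then $L(s)\cong\F_{q^2}$ and $F=\iota$. The loop defined by the deck
transformation lies in the second summand of $\HH(\Lambda)$, so it acts
trivially on the torsor. We choose an element of the torsor of
$\F_{q^2}$ once and for all. This gives an element of $t_s(\ul L)$ at
every inert point.

Suppose that $\pi:V'\to V$ is proper, $V'$ is smooth, $R\pi_*\cO=\cO$ and
$L'=\pi^*L$. The torsors $t_{s'}(\ul{L'})$ with $\pi(s')=s$ are copies of
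$t_s(\ul L)$. The isomorphism (T2) is the image under $-\otimes\ul L$ of
the identity $1=\sum_{s'}1$ in $k$. Hence it sends an element $x$ to
$\sum_{s'}x$.
\end{ex}

\section{The ideal of the diagonal}\label{sec:diag}

For a commutative $k$-algebra $R$, we let $C_2$ exchange the factors of
$R\otimes_kR$, and write $\fd$ for the kernel of multiplication.

\begin{lem}\label{traces}
If $R$ is smooth, then $(\fd^{j+1})^{C_2}=\tr(\fd^j)$ for all $j\ge0$.
\end{lem}

\begin{proof}
The ideal $\fd$ is generated by the invariants $\tr(a\otimes1)$, so
$\tr(\fd^j)\subset\fd^{j+1}$. The action is free off the diagonal, so we
may work near a point of the diagonal, with \'etale coordinates $x_i$.
Then $\bigoplus\fd^j/\fd^{j+1}=R[u_1,\dots,u_n]$ with
$u_i=\tr(x_i\otimes1)$, and $\tr$ induces the differential
$\sum u_i\,\partial/\partial x_i$. The square-free monomials in the $x_i$
are a basis of $R$ over its subring of squares. So this is the Koszul
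complex of the $u_i$, and it is exact in positive degrees. By induction,
\[
(\fd^{j+1})^{C_2}\subset\tr(\fd^j)+(\fd^N)^{C_2}\qquad\text{for all }N.
\]
Let $\mathfrak a=\tr(R\otimes R)$, an ideal of the ring of invariants
which generates $\fd$. For large $N$, the Artin--Rees lemma gives
$(\fd^N)^{C_2}\subset\mathfrak a\cdot(\fd^j)^{C_2}$, and this lies in
$\tr(\fd^j)$.
\end{proof}

\begin{defn}
A {\it filtration} of $R$ is a decreasing family of ideals $R^c$, for
rational $c\ge0$, with $R^0=R$ and $R^aR^b\subset R^{a+b}$. We put
\[
\fI^c=\sum\nolimits_{a+b=c}R^a\otimes R^b,\qquad
N^c=N^c(R)=\ul{\fd\cap\fI^c}.
\]
\end{defn}

\begin{lem}\label{tate}
If $R$ is reduced, then $(\fd\cap\fI^c)^{C_2}=\tr(\fI^c)$, and $\Psi N^c$
is the cone of the squaring map $R^{c/2}\to R^c$.
\end{lem}

\begin{proof}
The map $a\mapsto a\otimes a$ identifies $R^{c/2}$ with each Tate group
of $\fI^c$. To see this, pass to a filtered colimit so that only finitely
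many $R^a$ are involved, and choose a basis adapted to them; then
$\fI^c$ is a permutation module. Each Tate group of the trivial module
$R^c$ is $R^c$, and squaring is injective. Now take the Tate cohomology of
$0\to\fd\cap\fI^c\to\fI^c\to R^c\to0$.
\end{proof}

\begin{thm}\label{lift}
Let $R$ be a smooth filtered $k$-algebra. In the derived category of
$(R\otimes R)^{C_2}\otimes\Gamma$-modules, the $q$th power map
$N^c\to F_*N^{4c}$ lifts to a map
\[
\phi:N^c\to\Phi N^{4c}.
\]
The lift is coherently natural in $c$ and in the filtered algebra $R$,
and is compatible with rescaling the filtration.
\end{thm}

\begin{proof}
First consider a polynomial algebra $P$ over $R$, whose variables have
rational weights $\ge0$. Give $R$ weight $0$, and let $P^c$ be the part
of weight $\ge c$. Put $B_j=\fd^j\cap\fI^{4c}\subset P\otimes P$. The ideal
$\fd$ is homogeneous and $\tr$ preserves weights. So Lemma \ref{traces},
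applied to finitely many variables at a time, gives
$(B_{j+1})^{C_2}=\tr(B_j)$. Because $q\ge4$, the $q$th power map sends
$\fd\cap\fI^c$ into $B_4$. By Lemma \ref{J}(a) we obtain
\[
N^c(P)\xrightarrow{\,F\,}\ul{B_4}\to J\Lo\ul{B_3}\to
J\Lo J\Lo\ul{B_2}\to J_3\Lo\ul{B_1}=J_3\Lo N^{4c}(P).
\]
This is a zigzag of strict maps, linear over $(R\otimes R)^{C_2}$ except
for $F$. It is natural for all filtered homomorphisms between such
algebras, graded or not.

Next, to a filtered $R$-algebra $A$ attach the polynomial $R$-algebra with
one variable of weight $c$ for each element of each $A^c$. This is a
comonad. Applied to $R$, it gives a functorial simplicial algebra
$P_\bullet\to R$ of the above kind. Each $P^c_\bullet\to R^c$ is a weak
equivalence, because it has an extra degeneracy as a map of simplicial
sets.

It remains to show that $N^c(P_\bullet)\to N^c(R)$ is a weak equivalence.
Put $P^c=P$ for $c<0$. The Rees module $\bigoplus_{c\in\Q}P^c$ is torsion
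free, hence flat, over the monoid algebra $k[\Q_{\ge0}]$, and the same
holds for $R$. The degree $c$ parts of its tensor square and its exterior
square are $\fI^c$ and $\tr(\fI^c)$. These two functors preserve weak
equivalences of simplicial flat modules \cite[I.4.2.2.1]{Il}. By Lemma
\ref{tate}, the components of $N^c$ are $\tr(\fI^c)$ and the kernel of the
surjection $\fI^c\to P^c$, so we are done.
\end{proof}

Now let $X$ be a smooth projective variety, $S=\Sym^2X$, and let $\cO_X$
be filtered by coherent ideals. The open sets $\Sym^2U$, with $U$ affine,
cover $S$ and are closed under intersection. By Zariski descent, Theorem
\ref{lift} gives maps $\phi:N^c\to\Phi N^{4c}$ in $D^b(S,\Gamma)$, natural
in the filtered variety $X$. The pair $(N^0,\phi)$ does not depend on the
filtration, as one sees by comparing with the filtration that vanishes
for $c>0$. Off the diagonal, it is the pair $(\ul L,F)$ of Example
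\ref{free}, for the cover $X\times X\to S$.

\begin{ex}\label{filtrations}
We need two kinds of filtration.

(a) Let $D$ be a reduced divisor, possibly empty, and $Z$ an effective
$\Q$-divisor with support $D$. Take $R^c=\cO(-\up{cZ})$ and write $N(Z)$
for $N^1$, so that $N^c=N(cZ)$. If $Z'\ge Z$ then $N(Z')\subset N(Z)$,
and $\phi:N(Z)\to\Phi N(4Z)$ is natural in $Z$. Outside $\Sym^2D$ we have
$N(Z)=N^0$. We call $Z$ {\it small} if its coefficients are at most $1$.
In that case $\fI^1$ is the ideal of $D\times D$, so $N(Z)$ is the same
for all small $Z$.

(b) Let $x\in X(k)$ and take $R^c=\m_x^{\up c}$. We write $N_x(c)$ for
$N^c$. Note that $N_x(1)=N^0$.
\end{ex}

\begin{defn}
The pair $(X,D)$ is {\it acyclic} if $R\Gamma(X,\cO(-D))=0$, or if $D$ is
empty and $R\Gamma(X,\cO)=k$.
\end{defn}

\begin{lem}\label{acyclic}
{\rm(a)} If $(X,D)$ is acyclic and $Z$ is small, then $R\Gamma(S,N(Z))=0$.

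{\rm(b)} Let $\pi:X'\to X$ be a birational morphism of smooth projective
varieties such that $R\pi_*\cO(-\up{c\,\pi^*Z})=\cO(-\up{cZ})$ for all
$c\ge0$. Then $N(Z)\simeq R\pi_*N(\pi^*Z)$, where we also write $\pi$ for
$\Sym^2\pi$.
\end{lem}

\begin{proof}
By Lemma \ref{J}(b), it suffices to check this on $eN$ and $\Psi N$. The
first is the fiber of $\fI^1\to R^1$. The second is the cone of
$R^{1/2}\to R^1$, by Lemma \ref{tate}. If $n$ is sufficiently divisible,
there is a natural exact sequence
\[
0\to\bigoplus_{\substack{i+j=n+1\\ i,j\ge1}}R^{i/n}\boxtimes R^{j/n}\to
\bigoplus_{i+j=n}R^{i/n}\boxtimes R^{j/n}\to\fI^1\to0 .
\]
Part (b) now follows from the K\"unneth formula. So does (a) when
$D\ne\emptyset$, since every term has a factor $\cO(-D)$. When
$D=\emptyset$, both $\fI^1\to R^1$ and $R^{1/2}\to R^1$ induce
isomorphisms $k\to k$ on cohomology.
\end{proof}

\section{Contraction}\label{sec:contr}

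We treat the two cases of Example \ref{filtrations} together. In case
(a), $Z$ ranges over the effective $\Q$-divisors with support $D$, and
$Y=\Sym^2D$. In case (b), $Z$ ranges over the positive rational numbers,
$N(Z)$ means $N_x(Z)$, and $Y$ is the point $(x,x)$ of $S$.

We write $t_s(Z)$ for the local term of
$N(Z)\to\Phi N(4Z)\to\Phi N(Z)$. If $Z\le Z'\le4Z$, this map factors
through $\Phi N(Z')$, and rotation along $N(Z')\to N(Z)$ gives an
isomorphism $t_s(Z')\cong t_s(Z)$. By \ref{HH}(b), these isomorphisms are
transitive for $Z\le Z'\le Z''\le4Z$.

\begin{lem}\label{prozero}
Let $K$ be a Koszul complex on an open subset of $S$, with support in
$Y$. Fix $Z$ and a rational $\lambda>1$. Then
$N(\lambda cZ)\otimes K\to N(cZ)\otimes K$ is null-homotopic for all
large $c$.
\end{lem}

\begin{proof}
Use the filtration defined by $Z$, and choose $n$ so that it is constant
on each interval $((j-1)/n,j/n]$. The Rees algebra
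$\cR=\bigoplus_j\fI^{j/n}$ is finitely generated. It is therefore finite
over $\cR^{C_2}$, which is a finitely generated $\cO_S$-algebra. Hence
$H=\bigoplus_jH^*(N^{j/n}\otimes K)$ is a finite graded
$\cR^{C_2}$-module.

Work on an affine open set. The positive degree generators $\rho_i$ of
$\cR^{C_2}$ are functions vanishing on $Y$. So for some $\ell$, every
monomial $\rho^\alpha$ of length $\ell$ lies in the ideal defining $K$,
and acts on $H$ as zero when regarded as a function. For large $j$, each
element of $H_j$ is a sum of products $\rho^\alpha h$ with
$|\alpha|=\ell$. The transition map to the degree of $h$ sends such a
product to $h$ multiplied by the function $\rho^\alpha$, which is zero.
Thus there is a $d$ such that $H_j\to H_{j-d}$ vanishes for all large $j$,
and by quasi-compactness this holds globally.

All the complexes have their cohomology in the same $r+1$ consecutive
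degrees, where $r$ is the length of $K$. So a composite of $r+1$ maps
which vanish on cohomology is null-homotopic.
\end{proof}

\begin{thm}\label{contraction}
For each $s\in Y(k)$ there are canonical elements $o_s(Z)\in t_s(Z)$,
depending only on a neighborhood of $s$. They are preserved by
$t_s(Z')\cong t_s(Z)$ whenever $Z\le Z'\le2Z$. In the situation of Lemma
\ref{acyclic}(b), we have $o_s(Z)=\sum_{\pi(s')=s}o_{s'}(\pi^*Z)$.
\end{thm}

\begin{proof}
On a neighborhood of $s$, choose a Koszul complex $K$ on functions
vanishing at $s$, with support in $Y$. Write $\bar N(Z)$ for
$N(Z)\otimes K$; by (T4), it has the same local term as $N(Z)$. Call $Z$
{\it deep} if both of the maps
$\bar N(4Z)\to\bar N(3Z)\to\bar N(2Z)$ are null-homotopic. By Lemma
\ref{prozero}, all large multiples of any $Z$ are deep.

Suppose that $Z$ is deep. A null-homotopy of $\bar N(3Z)\to\bar N(Z)$
gives a null-homotopy of
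\[
\bar N(Z)\to\Phi\bar N(4Z)\to\Phi\bar N(3Z)\to\Phi\bar N(Z),
\]
and hence an element $o_s(Z)$. Two choices differ by a loop of maps from
$\bar N(3Z)$ to $\bar N(Z)$. This loop becomes trivial when composed with
the null map from $\bar N(4Z)$, so $o_s(Z)$ is well defined.

Suppose that $Z\le Z'\le2Z$ are both deep. A null-homotopy of
$\bar N(3Z)\to\bar N(2Z)$ gives a null-homotopy of
$a:\bar N(Z)\to\Phi\bar N(Z')$. Since rotation is natural in $a$, we get
corresponding elements of $t_s(Z)$ and $t_s(Z')$. The first is $o_s(Z)$.
The second is $o_s(Z')$, because $\phi$ is natural and
$\bar N(3Z')\to\bar N(Z')$ factors through $\bar N(3Z)\to\bar N(2Z)$.

For arbitrary $Z$, define $o_s(Z)$ by transport along $Z,2Z,4Z,\dots$
from a deep multiple. If $Z\le Z'\le2Z$, apply transitivity to the chain
$Z\le Z'\le2Z\le2Z'\le\cdots$. It shows that $o_s(Z')$ corresponds to
$o_s(Z)$. Two choices $K$ and $K'$ give the same elements, since by (T4)
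each gives the same elements as $K\otimes K'$.

For the last assertion, use $K$ at $s$ and $\pi^*K$ at all the points
$s'$. After scaling, we may assume that $\pi^*Z$ is deep for $\pi^*K$.
By Lemma \ref{acyclic}(b) and the projection formula, $R\pi_*$ carries the
null-homotopies for $\pi^*Z$ to null-homotopies for $Z$. Now apply (T2).
\end{proof}

\section{Parity Theorem}\label{sec:parity}

\begin{defn}\label{admissible}
Let $D$ be a reduced divisor on a smooth projective variety $X$. A
birational morphism $\pi:X'\to X$ from a smooth projective variety is
{\it admissible} for $D$ if it is an isomorphism over a neighborhood of
$(X\setminus D)(k)$, and
\[
R\pi_*\cO(-\up{c\,\pi^*D})=\cO(-\up{cD})\qquad\text{for all rational }c\ge0.
\]
We write $D'$ for the reduced preimage of $D$. Taking $c$ small, we see
that $(X',D')$ is acyclic if $(X,D)$ is.
\end{defn}

\begin{thm}\label{parity}
If $(X,D)$ is an acyclic pair, the set $(X\setminus D)(k)$ has a canonical
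orientation $o(X,D)$. Every admissible morphism $\pi:X'\to X$ carries
$o(X',D')$ to $o(X,D)$.
\end{thm}

\begin{proof}
Choose a small $Z$ with support $D$, and let $t_s$ be the local terms of
$N(Z)$. The rational points $s$ of $S=\Sym^2X$ are of five types:
\begin{enumerate}
\item points of $\Sym^2D$;
\item diagonal points $(x,x)$ with $x\notin D$;
\item pairs of conjugate quadratic points outside $D$;
\item pairs of rational points $\{x,y\}$ with $x\in D$ and $y\notin D$;
\item pairs of distinct rational points outside $D$.
\end{enumerate}
In the first four cases, $t_s$ has a preferred element. For type (1) it is
given by Theorem \ref{contraction}. For type (2) it is given by the same
theorem, since $N(Z)=N^0=N_x(1)$ near $s$. For type (3) it was fixed in
Example \ref{free}. For type (4), Example \ref{free} identifies $t_s$ with
the torsor of orderings of $\{x,y\}$, and we put $x$ first.

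By Example \ref{free} again, the sum of the $t_s$ of type (5) is the
torsor of orientations of $(X\setminus D)(k)$. By Lemma \ref{acyclic}(a)
and (T3), the sum of all the $t_s$ has a canonical element. Subtracting
the preferred elements of types (1)--(4) leaves an orientation.

We check that it does not depend on $Z$. If $Z\le Z'\le2Z$ are small, then
$N(Z')=N(Z)$, and rotation is the evident identification. It preserves the
element (T3), as well as the preferred elements of types (2)--(4). It
preserves those of type (1) by Theorem \ref{contraction}. Any two small
divisors are joined by a chain of such steps.

Finally, let $\pi$ be admissible, and take $Z=cD$ with both $Z$ and
$\pi^*Z$ small. By Lemma \ref{acyclic}(b) and (T2), we have
$t_s=\sum_{\pi(s')=s}t_{s'}$, and the elements (T3) correspond. The map
$\pi$ preserves types, and it is an isomorphism over the points of types
(2) and (5). The preferred elements of type (1) correspond by Theorem
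\ref{contraction}. Those of types (3) and (4) correspond by the last
paragraph of Example \ref{free}. Hence so do the orientations.
\end{proof}

\begin{cor}
Let $X$ be a smooth projective variety over $k$, of any dimension, with
$H^i(X,\cO_X)=0$ for all $i>0$. Then every automorphism of $X$ induces an
even permutation of $X(k)$.
\end{cor}

\begin{proof}
An automorphism is admissible for $D=\emptyset$, so it fixes
$o(X,\emptyset)$. Apply Lemma \ref{even}.
\end{proof}

\section{Threefolds}\label{sec:three}

Let $H$ be the plane at infinity in $\bP^3$. Both $(\bP^3,H)$ and
$(\bP^3,\emptyset)$ are acyclic. We need two consequences of resolution
of singularities in dimension three. Let $g$ be a rational map from
$\bP^3$ to a projective variety, regular on an open set $U$.

\begin{enumerate}
\item[(R1)] There is a smooth projective $k$-variety $X'\to\bP^3$, isomorphic
over $U$, on which $g$ is a morphism \cite[Prop.\,4.4]{CoP}. If
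$U=\A^3$, we may arrange that the preimage of $H$ has simple normal
crossings, by embedded resolution of surfaces \cite{CJS}.
\item[(R2)] Over $\bar k$, we can make $g$ a morphism by a sequence of
blow-ups with smooth centers. If $U=\A^3$, we may arrange that the
preimage of $H$ has simple normal crossings at every stage
\cite[Thm.\,1.3]{Cu}.
\end{enumerate}

The next lemma uses a standard splitting argument. Its case $D=\emptyset$
is known in all dimensions \cite{CR}.

\begin{lem}\label{vanishing}
Let $\pi:X'\to\bP^3$ be a birational morphism from a smooth projective
variety. Suppose either that $D=\emptyset$, or that $D=H$, $\pi$ is an
isomorphism over $\A^3$ and $\pi^{-1}(H)$ has simple normal crossings.
Then $R\pi_*\cO(-\up{c\,\pi^*D})=\cO(-\up{cD})$ for all rational $c\ge0$.
\end{lem}

\begin{proof}
We may work over $\bar k$. Let $\rho:X_2\to X_1$ be a birational morphism
of smooth projective varieties, and $Z=\sum z_iD_i$ a $\Q$-divisor on
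$X_1$ with simple normal crossings support. Consider the natural map
\begin{equation}\label{unit}
\cO(-\up Z)\to R\rho_*\cO(-\up{\rho^*Z}).
\end{equation}

Suppose first that $\rho$ blows up a smooth center of codimension $d$,
with exceptional divisor $E$. Then $\up{\rho^*Z}=\rho^*\up Z-aE$, where
$a=\sum\up{z_i}-\up{\sum z_i}$ and the sums run over the $D_i$ containing
the center. There are at most $d$ of these, so $0\le a<d$. Hence
$R\rho_*\cO(aE)=\cO$, and \eqref{unit} is an isomorphism.

In general, \eqref{unit} is split injective. Indeed, $\up Z-Z$ has
coefficients in $[0,1)$ and simple normal crossings support, so its
discrepancies exceed $-1$. This says that
$\rho^*(K_{X_1}+\up Z)\le K_{X_2}+\up{\rho^*Z}$, so pullback of forms gives a
map $\omega(\up Z)\to R\rho_*\omega(\up{\rho^*Z})$. Its Grothendieck dual is
left inverse to \eqref{unit}, since the composite is an endomorphism of
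a line bundle which is generically the identity.

Now apply (R2) to $\pi^{-1}$. We get $\rho:X''\to X'$ such that $\pi\rho$
is a sequence of blow-ups as above. The composite
\[
\cO(-\up{cD})\to R\pi_*\cO(-\up{c\,\pi^*D})\to
R(\pi\rho)_*\cO(-\up{c\,(\pi\rho)^*D})
\]
is an isomorphism, and the second map is split injective. Therefore both
maps are isomorphisms.
\end{proof}

\begin{thm}\label{main}
If $q=2^m\ge4$, every polynomial automorphism of $\A^3$ over $\F_q$
induces an even permutation of $\F_q^3$. Thus the permutations induced by
polynomial automorphisms are exactly the even ones.
\end{thm}

\begin{proof}
Let $f$ be an automorphism, regarded as a birational map of $\bP^3$. By
(R1), there is a smooth projective compactification $X'$ of $\A^3$, with
simple normal crossings boundary $D'$, such that the identity and $f$
extend to morphisms $\pi_1,\pi_2:X'\to\bP^3$. Since automorphisms are
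proper, $\pi_1^{-1}(\A^3)=\pi_2^{-1}(\A^3)=\A^3$. By Lemma \ref{vanishing},
both morphisms are admissible for $H$. By Theorem \ref{parity}, each
carries $o(X',D')$ to $o(\bP^3,H)$. Hence $f=\pi_2\pi_1^{-1}$ fixes
$o(\bP^3,H)$, and it is even by Lemma \ref{even}. Conversely, every even
permutation comes from a tame automorphism \cite{M1}.
\end{proof}

\begin{thm}\label{cremona}
Let $q=2^m\ge4$, and let $f$ be a birational map of $\bP^3$ over $\F_q$
such that $f$ and $f^{-1}$ are defined at every rational point. Then $f$
induces an even permutation of $\bP^3(\F_q)$.
\end{thm}

\begin{proof}
The map $f$ is an isomorphism $U\to f(U)$ between open neighborhoods of
$\bP^3(k)$. By (R1), we can write $f=\pi_2\pi_1^{-1}$, where
$\pi_1,\pi_2:X'\to\bP^3$ are isomorphisms over $U$ and $f(U)$ respectively.
By Lemma \ref{vanishing}, both are admissible for $D=\emptyset$. Hence $f$
fixes $o(\bP^3,\emptyset)$.
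\end{proof}

\begin{porism}\label{higher}
The dimension enters these two proofs only through (R1) and (R2). So all
polynomial automorphisms of $\A^n$, and all Cremona transformations of
$\bP^n$ as in Theorem \ref{cremona}, are even whenever (R1) and (R2) hold
for $\bP^n$. We do not know how to remove this hypothesis for $n\ge4$.
\end{porism}

\end{document}
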